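\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=7em]{geometry}
\usepackage{amssymb, amsfonts}
\usepackage{enumerate}
\usepackage{float}
\usepackage{booktabs}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HS}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vac}{\mathbf{1}}

\begin{document}

\title[Thompson Series of Moonshine Type are Monstrous]{Thompson Series of Moonshine Type Vertex Operator Algebras are Monstrous}
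\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frenkel, Lepowsky, and Meurman conjectured that the moonshine module is the only holomorphic vertex operator algebra with character $j - 744$.  We prove the consequence of their conjecture that was studied by Carnahan, Komuro, and Urano: on any strongly rational such algebra, the graded trace of any automorphism of finite order is one of the $171$ functions of Monstrous Moonshine.  The proof needs no computer search.  It also shows that a single automorphism of order~$9$ characterizes the moonshine module.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

In~\cite{CN79}, a principal modulus of a genus zero group was attached to each element of the Monster.  There are $171$ distinct such functions, and we call them monstrous.  Frenkel, Lepowsky, and Meurman constructed a vertex operator algebra~$V^\natural$ whose automorphism group is the Monster~\cite{FLM88}, and Borcherds proved that its graded traces are the monstrous functions~\cite{Bo92}.  His proof derives the so-called replication formulas from twisted product expansions.  These formulas account for the genus zero property~\cite{CG97}.

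They do not account for the list of functions that occur.  A computer search~\cite{ACMS92} found $157$ further completely replicable modular functions with integral coefficients, among them the three ``ghosts'' that Conway and Norton had already noticed.  Conway, McKay, and Sebbar singled out the monstrous functions by conditions on their invariance groups~\cite{CMS04}.  An explanation in terms of vertex operator algebras would follow from the conjecture, made in~\cite{FLM88}, that $V^\natural$ is determined by its most basic properties.  Tuite related this conjecture to the genus zero property~\cite{Tu95}.  To our knowledge, it is still open.

Some notation is required for Conjecture~\ref{conj:weak-uniqueness} and Theorem~\ref{maintheorem}.  A vertex operator algebra over~$\CC$ is strongly rational if it is simple, rational, $C_2$-cofinite, self-contragredient, and of CFT type.  It is holomorphic if, in addition, it is its own only irreducible module.  We say that $V = \bigoplus_k V_k$ is of \emph{moonshine type} if it is holomorphic, has central charge~$24$, and satisfies $V_1 = 0$.  The Thompson series of an automorphism~$g$ of finite order is
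\begin{gather*}
  T_g(\tau)
=
  \sum_{k \ge 0} \tr\big( g \,|\, V_k \big)\, q^{k - 1}
=
  q^{-1} + O(q)
\text{,}\qquad
  q = \exp(2 \pi i\, \tau)
\text{.}
\end{gather*}
In particular, $T_1 = J := j - 744$.  The uniqueness conjecture asserts that $V \cong V^\natural$.  It implies the following statement, which characterizes the monstrous functions without mentioning the Monster.

\begin{conjecture}[{cf.\ Carnahan, Komuro, Urano~\cite{CKU18}}]
\label{conj:weak-uniqueness}
If $V$ is of moonshine type and $g$ is an automorphism of~$V$ of finite order, then $T_g$ is monstrous.
\end{conjecture}

Carnahan, Komuro, and Urano tested the $157$ functions of~\cite{ACMS92} against the constraints of orbifold theory, and eliminated $154$ of them.  The functions 9a, 63a, and 117a passed their tests.  We settle all cases, without using either their computation or the one in~\cite{ACMS92}.

\begin{theorem}
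\label{maintheorem}
Conjecture~\ref{conj:weak-uniqueness} holds for all $V$ and all~$g$.
\end{theorem}

In fact, we show that at most $60$ of the $171$ functions can occur if $V \not\cong V^\natural$.  Of these, $44$ are the principal moduli~$T_{m+}$ of the groups $\Gamma_0(m)+$ with squarefree~$m$.  The other $16$ are the roots $\big( T_{m+}(h \tau) + h a \big)^{1/h}$ of rescaled principal moduli that are listed in Table~\ref{tab:roots}.  As a consequence, $V \cong V^\natural$ as soon as $V$ has an automorphism of order~$9$, for instance.

\begin{table}[H]
\begin{tabular}{rrrl@{\hspace{4em}}rrrl}
\toprule
$m$ & $h$ & $a$ & class & $m$ & $h$ & $a$ & class \\
\midrule
$2$  & $2$ & $52$ & 4B  & $1$  & $3$ & $248$ & 3C \\
$6$  & $2$ & $7$  & 12C & $7$  & $3$ & $3$   & 21C \\
$10$ & $2$ & $2$  & 20B & $13$ & $3$ & $1$   & 39B \\
$14$ & $2$ & $3$  & 28A & $19$ & $3$ & $1$   & 57A \\
$26$ & $2$ & $0$  & 52A & $31$ & $3$ & $0$   & 93AB \\
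$30$ & $2$ & $2$  & 60A & $2$  & $4$ & $26$  & 8C \\
$34$ & $2$ & $1$  & 68A & $10$ & $4$ & $1$   & 40A \\
$42$ & $2$ & $0$  & 84A & $26$ & $4$ & $0$   & 104AB \\
\bottomrule
\\
\end{tabular}
\caption{Classes of the Monster whose Thompson series is $( T_{m+}(h \tau) + h a )^{1/h}$; see~\cite{CN79}, where they carry the symbol $mh|h+$.  Theorem~\ref{thm:classification} recovers these triples.}
\label{tab:roots}
\end{table}

The main new ingredient is a constraint on fusion rules.  Let $U$ be the subalgebra of~$V$ that is fixed by~$g$, and let $X$ be an irreducible $U$-module of conformal weight $1 - 1/N$.  We prove that the $N$th fusion power of~$X$ is trivial.  To this end, we couple~$X$ to a free boson, which produces currents of weight one.  Since $U_1 = 0$, they generate an affine $\mathfrak{sl}_2$ of level~$N$.  This way of passing from parafermions to currents is due to Zamolodchikov and Fateev~\cite{ZF85}.  In the context of the Monster, a related enhancement of symmetry appears in the work of Paquette, Persson, and Volpato~\cite{PPV16}.  When combined with the description of the fusion group of~$U$ in~\cite{EMS20}, our constraint turns into a pair of linear congruences.  These yield invariance under Atkin--Lehner involutions, and they rule out 9a, 63a, and 117a.  The case distinction between~$V^\natural$ and the remaining possibilities follows Tuite~\cite{Tu95}.
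\vspace{1ex}

We close with an outline.  The published results on which we rely are collected in Section~\ref{sec:preliminaries}.  In Section~\ref{sec:rescaled}, we express a power of each Thompson series as a rescaled Thompson series.  The constraint on fusion rules is the subject of Section~\ref{sec:simple-currents}.  Section~\ref{sec:results} contains the classification that implies Theorem~\ref{maintheorem}, and Section~\ref{sec:conclusion} comments on what is left open.  The numerical data that enter are displayed in Appendix~\ref{appendix:tables}.

\section{Preliminaries}
\label{sec:preliminaries}

We write $e(x) = \exp(2 \pi i\, x)$, and $\HS$ for the upper half plane.  The conformal weight of a (twisted) module~$W$ is the least eigenvalue of~$L_0$ on it.  In central charge~$24$, its character is $\ch_W(\tau) = \tr\big( q^{L_0 - 1} \,|\, W \big)$.

\subsection{Principal moduli}
\label{ssec:principal-moduli}

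Let $\Gamma \subset \PSL_2(\RR)$ be commensurable with $\PSL_2(\ZZ)$.  A principal modulus for~$\Gamma$ is a function that induces an isomorphism from $\Gamma \backslash (\HS \cup \QQ \cup \{\infty\})$ to the Riemann sphere.

For squarefree~$m$, the group $\Gamma_0(m)+$ consists of the matrices
\begin{gather}
\label{eq:atkin-lehner}
  \frac{1}{\sqrt{l}}
  \begin{pmatrix} l w & x \\ m y & l z \end{pmatrix}
\text{,}\qquad
  l \mid m
\text{,}\quad
  w, x, y, z \in \ZZ
\text{,}
\end{gather}
of determinant~$1$.  It is generated by $\Gamma_0(m)$ and one such matrix for each prime $l \mid m$.  It has a single cusp, of width~$1$, it contains $\tau \mapsto -1/(m \tau)$, and the square of each of its elements lies in~$\Gamma_0(m)$.  Its genus is zero if and only if $m$ belongs to the following set of $44$ integers~\cite{Cu04}:
\begin{align*}
  \cM
=
  \big\{
  &1, 2, 3, 5, 6, 7, 10, 11, 13, 14, 15, 17, 19, 21, 22, 23, 26, 29, 30, 31, 33, 34, 35,
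\\
  &38, 39, 41, 42, 46, 47, 51, 55, 59, 62, 66, 69, 70, 71, 78, 87, 94, 95, 105, 110, 119
  \big\}
\text{.}
\end{align*}
For $m \in \cM$, we normalize the principal modulus by
\begin{gather*}
  T_{m+}(\tau)
=
  q^{-1} + c_m q + O(q^2)
\text{.}
\end{gather*}
All $T_{m+}$ are monstrous~\cite{CN79}.  The values of~$c_m$ that we need are reproduced in Table~\ref{tab:congruences}.

\begin{lemma}
\label{la:elliptic-points}
Let $m \in \cM$, $c \in \CC$, and $h > 1$.  Suppose that $T_{m+} + c$ is the $h$th power of a holomorphic function on~$\HS$.  Then it vanishes at an elliptic point of $\Gamma_0(m)+$ whose order is divisible by~$h$.  We have $h \in \{2, 3, 4, 6\}$, and moreover:
\begin{enumerate}[(i)]
\item If $3 \mid h$, then all prime divisors $p \ne 3$ of~$m$ satisfy $p \equiv 1 \pmod{3}$.  If $h = 6$, then $3 \mid m$.
\item If $h = 4$, then $m \in \{2, 10, 26, 34\}$.
\end{enumerate}
\end{lemma}
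\begin{proof}
Since the only cusp is a pole, $T_{m+} + c$ has a zero in~$\HS$.  Its multiplicity is the order of the stabilizer, which is cyclic.  Hence $\Gamma_0(m)+$ contains an element of order~$h$.  The square of the trace of~\eqref{eq:atkin-lehner} is $l (w + z)^2$.  For an elliptic element it equals $0$, $1$, $2$, or~$3$, and the order is $2$, $3$, $4$, or~$6$, respectively.

An element of order~$3$ has $l = 1$.  It is triangular modulo every $p \mid m$, so that $X^2 + X + 1$ has a root modulo~$p$.  An element of order~$6$ has $l = 3$.  An element of order~$4$ has $l = 2$, and its square is an element of~$\Gamma_0(m)$ of trace~$0$.  In this case $m$ is even, and $X^2 + 1$ has a root modulo every $p \mid m$.  Inspecting~$\cM$, we obtain~(ii).
\end{proof}

\begin{example}
\label{ex:elliptic-values}
We determine the elliptic points for $m = 2$ and $m = 6$.  By the Gauss--Bonnet formula, their orders~$\nu$ satisfy $\sum (1 - 1/\nu) = 5/4$ and $3/2$, respectively.  So there are at most two and three of them.  One is $i / \sqrt{m}$.  Set
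\begin{gather*}
  x_2
=
  \Big( \frac{\eta(\tau)}{\eta(2 \tau)} \Big)^{24}
\quad\text{and}\quad
  x_6
=
  \Big( \frac{\eta(2 \tau)\, \eta(3 \tau)}{\eta(\tau)\, \eta(6 \tau)} \Big)^{12}
=
  q^{-1} \prod_{\gcd(k, 6) = 1} (1 - q^k)^{-12}
\text{.}
\end{gather*}
The classical formulas $T_{2+} = x_2 + 24 + 4096 / x_2$ and $T_{6+} = x_6 - 12 + 1 / x_6$ give
\begin{gather*}
  T_{2+} + 104 = \frac{(x_2 + 64)^2}{x_2}
\text{,}\qquad
  T_{6+} + 14 = \frac{(x_6 + 1)^2}{x_6}
\text{,}\qquad
  T_{6+} + 10 = \frac{(x_6 - 1)^2}{x_6}
\text{.}
\end{gather*}
These three functions have multiple zeros, and they do not vanish on the imaginary axis, where $x_2 > 0$ and $x_6 > 1$.  Their zeros are therefore the remaining elliptic points.
\end{example}

\subsection{Simple currents and cyclic orbifolds}
\label{ssec:orbifolds}

We call a strongly rational vertex operator algebra~$U$ \emph{pointed} if all its irreducible modules are simple currents, and all of them except for~$U$ have positive conformal weight.  The irreducible modules~$W^\sigma$ are then indexed by a finite abelian group~$D$, the fusion group, with $W^0 = U$.  Their conformal weights define a quadratic form $\Delta : D \rightarrow \QQ / \ZZ$; see~\cite[Section~3]{EMS20}.  The vertex operator algebra~$V_L$ of a positive definite even lattice is pointed, with $D = L' / L$ and $\Delta(\lambda) = (\lambda, \lambda) / 2$.  Tensor products of pointed algebras are pointed.

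\begin{theorem}[{\cite[Section~4]{EMS20}}]
\label{thm:extension}
Let $U$ be pointed, and let $I \subseteq D$ be a subgroup on which $\Delta$ vanishes.  Then the $U$-module $\bigoplus_{\sigma \in I} W^\sigma$ carries the structure of an $I$-graded, strongly rational vertex operator algebra that extends~$U$.  This structure is unique up to isomorphism.  It is holomorphic if $|I|^2 = |D|$.
\end{theorem}

From now on, $V$ is of moonshine type, and $g$ is an automorphism of~$V$ of finite order~$n$.  Its fixed point subalgebra is denoted by~$V^g$.

\begin{theorem}[{Dong, Li, Mason~\cite{DLM00}}]
\label{thm:twisted-modules}
Up to isomorphism, there is a unique irreducible $g$-twisted $V$-module~$V(g)$.  Its conformal weight~$\rho(g)$ is rational.  The series $T_g$ is holomorphic on~$\HS$, and $T_g(-1/\tau)$ is a nonzero multiple of $\ch_{V(g)}(\tau)$.
\end{theorem}

The next theorem builds on the regularity of~$V^g$, which was established in~\cite{Mi15, CM16}.

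\begin{theorem}[{van Ekeren, M\"oller, Scheithauer~\cite[Section~5]{EMS20}}]
\label{thm:orbifold}
Assume that $\rho(g^i) > 0$ whenever $g^i \ne 1$.  Then $n^2 \rho(g)$ is an integer.  Let $0 \le r < n$ be its residue modulo~$n$.  The algebra~$V^g$ is pointed, with
\begin{gather*}
  D
=
  \ZZ^2 \big/ \big\langle (0, n),\, (n, -2 r) \big\rangle
\quad\text{and}\quad
  \Delta(i, j)
=
  \frac{r i^2}{n^2} + \frac{i j}{n}
\text{.}
\end{gather*}
We have $V(g^i) = \bigoplus_{j \bmod n} W^{(i, j)}$, and $g$ acts on $W^{(0, j)} \subseteq V$ by $e(j / n)$.  The characters $\chi_{i, j}$ of the $W^{(i, j)}$ satisfy
\begin{gather*}
  \chi_{i, j}(\tau + 1)
=
  e\big( \Delta(i, j) \big)\, \chi_{i, j}(\tau)
\text{,}\qquad
  \chi_{i, j}(-1/\tau)
=
  \frac{1}{n} \sum_{(i', j') \in D}
  e\Big( - \frac{2 r i i'}{n^2} - \frac{i j' + i' j}{n} \Big)\, \chi_{i', j'}(\tau)
\text{.}
\end{gather*}
\end{theorem}

\subsection{Replication formulas}
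\label{ssec:replication}

The following theorem is due to Borcherds~\cite{Bo92} and to Cummins and Gannon~\cite{CG97}.  Their arguments apply to every~$V$ of moonshine type, as recorded in~\cite{CKU18}.

\begin{theorem}
\label{thm:replication}
For $k \ge 1$, let $P_k$ be the polynomial with $P_k(T_g) = q^{-k} + O(q)$.  Then
\begin{gather}
\label{eq:replication}
  P_k\big( T_g(\tau) \big)
=
  \sum_{l d = k}\; \sum_{b \bmod d}
  T_{g^l}\Big( \frac{l \tau + b}{d} \Big)
\text{.}
\end{gather}
The invariance group~$\Gamma_g \subset \PSL_2(\RR)$ of~$T_g$ is commensurable with $\PSL_2(\ZZ)$, and $T_g$ is a principal modulus for it.
\end{theorem}

\section{Rescaled Thompson series}
\label{sec:rescaled}

A principal modulus can be recognized from its leading term at any of its poles.  We use this first to verify the hypothesis of Theorem~\ref{thm:orbifold}.

\begin{lemma}
\label{la:leading-term}
Let $\gamma \in \SL_2(\ZZ)$, and suppose that the expansion of $T_g(\gamma \tau)$ has leading term $\epsilon\, q^{-t}$ with $t > 0$.  Then $t \in \QQ$, and there is $b \in \QQ$ such that
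\begin{gather*}
  T_g(\gamma \tau) = T_g(t \tau + b)
\quad\text{and}\quad
  e(-b) = \epsilon
\text{.}
\end{gather*}
In particular, if $\epsilon$ is a positive real number, then $\epsilon = 1$ and $T_g(\gamma \tau) = T_g(t \tau)$.
\end{lemma}
\begin{proof}
Both $\infty$ and $\gamma \infty$ are poles of~$T_g$.  By Theorem~\ref{thm:replication}, we have $\gamma \infty = \delta \infty$ for some $\delta \in \Gamma_g$.  The map $\delta^{-1} \gamma$ fixes~$\infty$ and permutes the cusps.  Hence it equals $\tau \mapsto t' \tau + b$ with rational $t' > 0$ and~$b$.  Now compare the leading terms in $T_g(\gamma \tau) = T_g(t' \tau + b)$.
\end{proof}

\begin{proposition}
\label{prop:positivity}
If $g \ne 1$, then either $\rho(g) \ge 1$, or $\rho(g) = 1 - 1/N$ for an integer $N \ge 2$.
\end{proposition}
\begin{proof}
Suppose that $t = 1 - \rho(g)$ is positive.  By Theorem~\ref{thm:twisted-modules} and Lemma~\ref{la:leading-term}, we have $T_g(-1/\tau) = T_g(t \tau + b)$.  Thus $\Gamma_g$ contains $\tau \mapsto -t / (\tau + k - b)$ for all $k \in \ZZ$.  The trace of this transformation is $\pm (k - b) / \sqrt{t}$.  It is an algebraic integer, because some power of the transformation lies in $\PSL_2(\ZZ)$.  Taking the difference for $k = 1$ and $k = 0$, we see that $N = 1/t$ is an integer.

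If $N = 1$, then $b$ is an integer, too.  In this case $T_g$ is invariant under $\SL_2(\ZZ)$, so that $T_g = J$.  Since $g$ has finite order, this forces $g = 1$.
\end{proof}

Theorem~\ref{thm:orbifold} therefore applies to all~$g$.  With $r$ as in that theorem, we factor the order of~$g$ as
\begin{gather*}
  n = m h
\text{,}\qquad
  m = m(g) := \gcd(r, n)
\text{,}\qquad
  h = h(g) := n / m
\text{.}
\end{gather*}
Thus $h = 1$ if and only if $r = 0$, that is, $\rho(g) \in \frac{1}{n} \ZZ$.  For $k \mid n$, we have $\rho(g^k) \equiv \Delta(k, j) \pmod{1}$ for some~$j$, and hence $(n/k)^2 \rho(g^k) \equiv r \pmod{n/k}$.  This shows that
\begin{gather}
\label{eq:powers}
  m(g^k)
=
  \gcd(m, n / k)
\qquad\text{for all $k \mid n$.}
\end{gather}

For $(i, k) \in \ZZ^2$, define
\begin{gather*}
  Z(i, k;\, \tau)
:=
  e\Big( \frac{r i k}{n^2} \Big)
  \sum_{j \bmod n} e\Big( \frac{j k}{n} \Big)\, \chi_{i, j}(\tau)
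\text{.}
\end{gather*}
We have $Z(0, k) = T_{g^k}$ and $Z(1, 0) = \ch_{V(g)}$.  From $\chi_{n c, j} = \chi_{0, j + 2 r c}$, we find that
\begin{gather}
\label{eq:quasi-periodicity}
  Z(n c, d)
=
  e(- r c d / n)\, T_{g^d}
\qquad\text{for all $c, d \in \ZZ$.}
\end{gather}

\begin{lemma}
\label{la:transformation}
If $\gamma \in \SL_2(\ZZ)$ has bottom row $(c, d)$, then $T_g(\gamma \tau) = Z(c, d;\, \tau)$.
\end{lemma}
\begin{proof}
The first transformation law in Theorem~\ref{thm:orbifold} gives $Z(i, k;\, \tau + 1) = Z(i, i + k;\, \tau)$.  In the second one, choose representatives with $k \le i' < k + n$.  The sum over~$j$ in $Z(i, k;\, -1/\tau)$ then vanishes unless $i' = k$, and we are left with
\begin{gather*}
  Z(i, k;\, -1/\tau)
=
  e\Big( - \frac{r i k}{n^2} \Big)
  \sum_{j' \bmod n} e\Big( - \frac{i j'}{n} \Big)\, \chi_{k, j'}(\tau)
=
  Z(k, -i;\, \tau)
\text{.}
\end{gather*}
Hence $Z(v;\, \gamma \tau) = Z(v \gamma;\, \tau)$ for all row vectors $v \in \ZZ^2$ and all $\gamma \in \SL_2(\ZZ)$.  Take $v = (0, 1)$.
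\end{proof}

\begin{proposition}
\label{prop:rescaling}
Set $a = a(g) := \tr( g \,|\, V_h )$.
\begin{enumerate}[(i)]
\item We have $T_g(-1/\tau) = \ch_{V(g)}(\tau)$.  If $\rho(g) = 1 - 1/N < 1$, then $\ch_{V(g)}(\tau) = T_g(\tau / N)$.  In this case, the coefficients of~$T_g$ are nonnegative integers, and the lowest weight space of~$V(g)$ has dimension~$1$.
\item If $h = 1$, then $T_g$ is invariant under $\Gamma_0(n)$.
\item We have $T_g \in q^{-1} \CC[[q^h]]$, and
\begin{gather*}
  T_g(\tau)^h
=
  T_{g^h}(h \tau) + h a
\text{.}
\end{gather*}
\end{enumerate}
\end{proposition}
\begin{proof}
Part~(i) follows from Lemmas~\ref{la:transformation} and~\ref{la:leading-term}, since the leading coefficient of a character is positive.  If $h = 1$ and $\gamma \in \Gamma_0(n)$ has lower right entry~$d$, then $T_g(\gamma \tau) = T_{g^d}(\tau)$ by~\eqref{eq:quasi-periodicity}.  The leading term is $q^{-1}$, so that Lemma~\ref{la:leading-term} yields~(ii).

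For~(iii), let $\gamma$ have bottom row $(n, 1)$.  By~\eqref{eq:quasi-periodicity} and Lemma~\ref{la:leading-term},
\begin{gather*}
  e(-r/n)\, T_g(\tau)
=
  T_g(\gamma \tau)
=
  T_g(\tau + r/n)
\text{.}
\end{gather*}
As $r/n$ has denominator~$h$, all exponents that occur in~$T_g$ are congruent to $-1$ modulo~$h$.  Consequently, $T_g^h = q^{-h} + h a + O(q^h)$ and $P_h(X) = X^h - h a$.

Now consider~\eqref{eq:replication} with $k = h$.  If $l d = h$, then $h(g^l) = d$ by~\eqref{eq:powers}.  All exponents in~$T_{g^l}$ are thus congruent to $-1$ modulo~$d$, and the sum over~$b$ vanishes unless $d = 1$.  The remaining term is $T_{g^h}(h \tau)$.
\end{proof}

\section{Simple currents of small conformal weight}
\label{sec:simple-currents}

The following theorem is where we exploit that there are no currents of weight one.

\begin{theorem}
\label{thm:order}
Let $U$ be pointed with $U_1 = 0$.  If $W^\sigma$ has conformal weight $1 - 1/N$ for an integer $N \ge 2$, then $N \sigma = 0$ in the fusion group.
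\end{theorem}
\begin{proof}
Choose a positive multiple~$M$ of~$N$ with $M \sigma = 0$, and a vector~$\alpha$ with $(\alpha, \alpha) = 2 / N$.  The lattice $L = \ZZ M \alpha$ is even, and $\alpha \in L'$.  The element $(\sigma, \alpha + L)$ of the fusion group of $U \otimes V_L$ has order~$M$, and the corresponding module has integral weights.  Hence $\Delta$ vanishes on the subgroup that it generates.  Theorem~\ref{thm:extension} provides a strongly rational vertex operator algebra
\begin{gather*}
  A
=
  \bigoplus_{k \bmod M} W^{k \sigma} \otimes V_{k \alpha + L}
=
  \bigoplus_{k \in \ZZ} A^k
\text{,}\qquad
  A^k := W^{k \sigma} \otimes \pi_{k \alpha}
\text{.}
\end{gather*}
Here $\pi_{k \alpha}$ is the Fock module of momentum~$k \alpha$, whose conformal weight is $k^2 / N$.  We view $\alpha$ as an element of~$A_1$.  Its zero mode acts on~$A^k$ by $2 k / N$.

The space~$A_1$ is a Lie algebra with bracket $[x, y] = x_0 y$.  Since $A$ is strongly rational, $x_1 y = \langle x, y \rangle \vac$ defines a nondegenerate, symmetric, invariant form on it, and the modes satisfy
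\begin{gather}
\label{eq:affine}
  [x_s, y_t]
=
  [x, y]_{s + t} + s\, \langle x, y \rangle\, \delta_{s + t, 0}
\text{.}
\end{gather}
The conformal weight of~$A^1$ is $(1 - 1/N) + 1/N = 1$, so there is a nonzero $E \in A^1 \cap A_1$.  By invariance, the form pairs $A^1 \cap A_1$ with $A^{-1} \cap A_1$.  Pick $F \in A^{-1} \cap A_1$ with $\langle E, F \rangle = N$.

Set $H = [E, F]$.  It lies in $A^0 \cap A_1$, which equals $\CC \alpha$ because $U_1 = 0$.  From
\begin{gather*}
  \langle \alpha, H \rangle
=
  \langle [\alpha, E], F \rangle
=
  2
\quad\text{and}\quad
  \langle \alpha, \alpha \rangle = 2 / N
\end{gather*}
we deduce that $H = N \alpha$.  Thus $H_0$ acts on~$A^k$ by~$2 k$.  We have $[F_1, E_{-1}] = N - H_0$ by~\eqref{eq:affine}, and therefore
\begin{gather*}
  F_1 E_{-1}^k \vac
=
  \sum_{s = 0}^{k - 1} (N - 2 s)\, E_{-1}^{k - 1} \vac
=
  k (N - k + 1)\, E_{-1}^{k - 1} \vac
\text{.}
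\end{gather*}
By induction on $k \le N$, the vector $E_{-1}^N \vac$ is nonzero.  It has weight~$N$, and it lies in $W^{N \sigma} \otimes \pi_{N \alpha}$.  The second factor has conformal weight~$N$, so that the conformal weight of~$W^{N \sigma}$ is not positive.  Since $U$ is pointed, we conclude that $N \sigma = 0$.
\end{proof}

We return to $V$ and~$g$, and keep the notation $n$, $r$, and $m$ from Section~\ref{sec:rescaled}.

\begin{corollary}
\label{cor:congruences}
Let $p$ be a prime divisor of~$m$ with $\rho(g^{n/p}) < 1$.  Then $\rho(g^{n/p}) = 1 - 1/p$.  The lowest weight space of $V(g^{n/p})$ has dimension~$1$, and it is contained in a module $W^{(n/p,\, j)}$ with
\begin{gather}
\label{eq:congruences}
  p j \equiv -p - r \pmod{p^2}
\quad\text{and}\quad
  p j \equiv -2 r \pmod{n}
\text{.}
\end{gather}
In particular, if $p^2 \mid n$, then $r \equiv p \pmod{p^2}$.
\end{corollary}
\begin{proof}
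By~\eqref{eq:powers}, we have $h(g^{n/p}) = 1$, that is, $\rho(g^{n/p}) \in \frac{1}{p} \ZZ$.  Proposition~\ref{prop:positivity} then shows that $\rho(g^{n/p}) = 1 - 1/p$.  The lowest weight space has dimension~$1$ by Proposition~\ref{prop:rescaling}(i).  It is thus contained in a single summand $W^{(n/p,\, j)}$, whose conformal weight is $1 - 1/p$.

The first congruence restates that $\Delta(n/p, j) = r / p^2 + j / p$ equals $-1/p$ modulo~$1$.  Theorem~\ref{thm:order}, applied to $U = V^g$, says that $(n, p j) = (0, p j + 2 r)$ vanishes in~$D$.  This is the second congruence.  Subtracting one from the other, we obtain the last claim.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:results}

Theorem~\ref{maintheorem} will be deduced from Theorem~\ref{thm:classification}.  We begin with a criterion that makes Corollary~\ref{cor:congruences} available whenever $V \not\cong V^\natural$.  The argument goes back to Tuite~\cite{Tu95}, and we include it for completeness.

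\begin{proposition}
\label{prop:criterion}
If $V$ has an automorphism~$g$ of prime order~$p$ with $h(g) = 1$ and $\rho(g) \ge 1$, then $V \cong V^\natural$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:rescaling}, $T_g$ is a function on $X_0(p)$ with a single, simple pole.  Hence $p \in \{2, 3, 5, 7, 13\}$, and
\begin{gather*}
  T_g(\tau)
=
  \Big( \frac{\eta(\tau)}{\eta(p \tau)} \Big)^k + k
\text{,}\qquad
  k = \frac{24}{p - 1}
\text{.}
\end{gather*}
Evaluating at the cusp~$0$, we find that $\dim V(g)_1 = k > 0$.

We have $D = (\ZZ / p \ZZ)^2$ and $\Delta(i, j) = i j / p$.  By Theorem~\ref{thm:extension}, $V' = \bigoplus_i W^{(i, 0)}$ is holomorphic of central charge~$24$.  It contains $V(g)_1$, so that $V'_1 \ne 0$.  Let $g'$ be the automorphism of~$V'$ that acts on $W^{(i, 0)}$ by $e(i / p)$.  Its fixed point subalgebra is~$V^g$, and so it fixes no nonzero vector in~$V'_1$.

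Dong and Mason~\cite{DM04} proved that in this situation either $V'_1$ is semisimple, or $V'$ is the algebra~$V_\Lambda$ of the Leech lattice.  The former is impossible, since an automorphism of finite order of a nonzero semisimple Lie algebra has nonzero fixed vectors.  So $V' \cong V_\Lambda$, and $g'$ is a lift of a fixed point free isometry of~$\Lambda$ of order~$p$, by~\cite{DN99}.  All lifts of such an isometry are conjugate.  The algebra $V = \bigoplus_j W^{(0, j)}$ is the extension of~$V^g$ by the only other isotropic subgroup of order~$p$.  In other words, it is the orbifold of~$V_\Lambda$ by~$g'$.  This orbifold is isomorphic to~$V^\natural$: see~\cite{FLM88} for $p = 2$, \cite{CLS18} for $p = 3$, and~\cite{ALY18} for $p \in \{3, 5, 7, 13\}$.
\end{proof}

\begin{theorem}
\label{thm:classification}
Suppose that $V$ is of moonshine type and $V \not\cong V^\natural$.  Let $g$ be an automorphism of finite order, and set $m = m(g)$, $h = h(g)$, and $a = a(g)$.  Then $m \in \cM$.  Either $h = 1$ and $T_g = T_{m+}$, or $(m, h, a)$ occurs in Table~\ref{tab:roots} and
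\begin{gather*}
  T_g(\tau)
=
  \big( T_{m+}(h \tau) + h a \big)^{1/h}
\text{.}
\end{gather*}
\end{theorem}

\begin{corollary}
\label{cor:classification}
Theorem~\ref{maintheorem} is true.  Moreover, if $V$ is of moonshine type and has an automorphism whose order is finite and does not belong to
\begin{gather*}
  \cM \cup \big\{ 4, 8, 12, 20, 28, 40, 52, 57, 60, 68, 84, 93, 104 \big\}
\text{,}
\end{gather*}
then $V \cong V^\natural$.
\end{corollary}
\begin{proof}
If $V \cong V^\natural$, then $g$ is an element of the Monster, and $T_g$ is monstrous by~\cite{Bo92}.  Otherwise, $T_g$ is one of the $60$ functions in Theorem~\ref{thm:classification}, all of which are monstrous.  In that case the order of~$g$ is $m h$, which belongs to the displayed set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
For each prime $p \mid m$, the automorphism $g^{n/p}$ has order~$p$, and $h(g^{n/p}) = 1$ by~\eqref{eq:powers}.  Proposition~\ref{prop:criterion} shows that $\rho(g^{n/p}) < 1$.  Thus Corollary~\ref{cor:congruences} applies to all prime divisors of~$m$.  If $p^2$ divided~$m$, then it would divide both $n$ and~$r$, contradicting the last claim of that corollary.  So $m$ is squarefree.

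\smallskip
\emph{The case $h = 1$.}
Here $n = m$ and $r = 0$, and $T_g$ is invariant under $\Gamma_0(m)$ by Proposition~\ref{prop:rescaling}(ii).  Fix a prime $p \mid m$, and choose $\gamma = \left(\begin{smallmatrix} w & x \\ m/p & p \end{smallmatrix}\right) \in \SL_2(\ZZ)$.  By Lemma~\ref{la:transformation},
\begin{gather*}
  T_g(\gamma \tau)
=
  \sum_{j \bmod m} e(p j / m)\, \chi_{m/p,\, j}(\tau)
\text{.}
\end{gather*}
By Corollary~\ref{cor:congruences}, the leading term is $e(p j / m)\, q^{-1/p}$ for some~$j$ with $p j \equiv 0 \pmod{m}$.  Lemma~\ref{la:leading-term} gives $T_g(\gamma \tau) = T_g(\tau / p)$.  Replacing $\tau$ by~$p \tau$, we see that $T_g$ is invariant under $\left(\begin{smallmatrix} p w & x \\ m & p \end{smallmatrix}\right)$.  As $p$ was arbitrary, $T_g$ is invariant under $\Gamma_0(m)+$.  On the associated curve it has a single, simple pole.  Hence $m \in \cM$ and $T_g = T_{m+}$.

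\smallskip
\emph{Constraints in the case $h > 1$.}
By~\eqref{eq:powers}, we have $m(g^h) = m$ and $h(g^h) = 1$.  The previous case shows that $m \in \cM$, and Proposition~\ref{prop:rescaling}(iii) yields
\begin{gather}
\label{eq:root}
  G(\tau)
:=
  T_{m+}(\tau) + h a
=
  T_g(\tau / h)^h
\text{.}
\end{gather}
It remains to determine the possible triples $(m, h, a)$.  Lemma~\ref{la:elliptic-points} applies to~$G$, so that $h \in \{2, 3, 4, 6\}$.

Since $G$ is invariant under $\tau \mapsto -1/(m \tau)$, we have $T_g(-1/\tau)^h = G(-h / \tau) = G(\tau / n)$.  Comparing leading terms, we obtain
\begin{gather}
\label{eq:type}
  \rho(g) = 1 - \frac{1}{n h}
\text{,}\quad\text{and hence}\quad
  r \equiv -m \pmod{n}
\text{.}
\end{gather}
By Proposition~\ref{prop:rescaling}(i), the coefficients of $T_g = q^{-1} (1 + a q^h + a' q^{2 h} + \cdots)$ are nonnegative integers.  In particular, $G$ does not vanish on the imaginary axis.  The coefficient of~$q$ in~\eqref{eq:root} is $c_m = \binom{h}{2} a^2 + h a'$, whence
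\begin{gather}
\label{eq:bound}
  0 \le a \in \ZZ
\quad\text{and}\quad
  \tbinom{h}{2}\, a^2 \le c_m
\text{.}
\end{gather}

Finally, let $p$ be a prime that divides~$m$ but not~$h$.  Then $m(g^p) = m / p$ and $h(g^p) = h$ by~\eqref{eq:powers}.  On~$V_h$, we have the congruence of algebraic integers $\tr(g^p) \equiv \tr(g)^p \pmod{p}$.  Both traces are rational integers, so that
\begin{gather}
\label{eq:power-congruence}
  a(g) \equiv a(g^p) \pmod{p}
\text{.}
\end{gather}

\smallskip
\emph{The case $3 \mid h$.}
Assume that $3 \mid m$.  Then $9 \mid n$, and Corollary~\ref{cor:congruences} gives $r \equiv 3 \pmod{9}$.  On the other hand, $m / 3 \equiv 1 \pmod{3}$ by Lemma~\ref{la:elliptic-points}(i), so that $r \equiv -m \equiv -3 \pmod{9}$ by~\eqref{eq:type}.  This is a contradiction.

So $3 \nmid m$.  Lemma~\ref{la:elliptic-points}(i) now leaves $h = 3$ and $m \in \{1, 7, 13, 19, 31\}$.  If $m = 1$, then $G$ vanishes at $e(1/3)$.  Hence $G = j$ and $a = 248$.  In the other four cases, \eqref{eq:power-congruence} reads $a \equiv 248 \pmod{m}$.  Together with~\eqref{eq:bound}, this gives $a = 3, 1, 1, 0$, respectively; see Table~\ref{tab:congruences}.

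\smallskip
\emph{The case $h = 2$.}
If $m$ is odd, then $m(g^m) = 1$ and $h(g^m) = 2$.  The function~$G$ that belongs to~$g^m$ then vanishes at~$i$, which is impossible.  So $m$ is even.

The zero of~$G$ is an elliptic point that is inequivalent to $i / \sqrt{m}$.  For $m = 2$, Example~\ref{ex:elliptic-values} shows that $a = 52$.  For $m = 6$, it shows that $a \in \{5, 7\}$.  Since $a \equiv 52 \pmod{3}$ by~\eqref{eq:power-congruence}, we have $a = 7$.

We treat the other even $m \in \cM$ in increasing order.  For each of them, except for $66$ and~$110$, Table~\ref{tab:congruences} names a prime $p \mid m$ such that $a(g^p)$ has already been determined.  It also displays the residue of~$a$ that is prescribed by~\eqref{eq:power-congruence}, and the bound that follows from~\eqref{eq:bound}.  For example, if $m = 14$, then $a \equiv 52 \equiv 3 \pmod{7}$ and $a^2 \le 11$, so that $a = 3$.  If $m = 22$, then $a \equiv 8 \pmod{11}$ and $a^2 \le 5$, which is impossible.  Altogether, there is no solution for $m \in \{22, 38, 46, 62, 70, 78, 94\}$.  For $m \in \{10, 14, 26, 30, 34, 42\}$, the only solution is the one in Table~\ref{tab:roots}.  The values $66$ and $110$ are excluded, because $m(g^3)$ or $m(g^5)$ would equal~$22$.

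\smallskip
\emph{The case $h = 4$.}
By Lemma~\ref{la:elliptic-points}(ii), we have $m \in \{2, 10, 26, 34\}$.  If $m = 2$, then $a = 26$ by Example~\ref{ex:elliptic-values}.  Otherwise, $a \equiv 26 \pmod{m / 2}$ and $6 a^2 \le c_m$.  This gives $a = 1$ for $m = 10$ and $a = 0$ for $m = 26$, and it has no solution for $m = 34$.

\smallskip
The triples that remain are exactly those in Table~\ref{tab:roots}.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

The monstrous functions are precisely the Thompson series of automorphisms of finite order of vertex operator algebras of moonshine type.  Hence no single Thompson series can distinguish such an algebra from~$V^\natural$.  The functions 9a, 63a, and 117a correspond to $(m, h) = (3, 3)$, $(21, 3)$, and $(39, 3)$.  Our proof identifies what is wrong with them.  In each case, the ground state of the twisted sector of order~$3$ would generate a simple current of conformal weight~$2/3$ whose cube is nontrivial.  Theorem~\ref{thm:order} forbids this in the absence of currents of weight one.

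We have not proved the uniqueness conjecture itself.  Our arguments start from an automorphism, and they say nothing about an algebra that has none.  Corollary~\ref{cor:classification} reduces uniqueness to the construction of one automorphism of suitable order, such as $9$, $16$, or~$24$.

It would be natural to continue with noncyclic groups.  Theorem~\ref{thm:order} applies to every pointed fixed point subalgebra, and the resulting congruences should restrict further the finite groups that can act on an algebra $V \not\cong V^\natural$ of moonshine type.

\begin{appendix}

\section{Tables}
\label{appendix:tables}

\begin{table}[H]
\begin{tabular}{rrr@{\hspace{2.5em}}rrr@{\hspace{2.5em}}r@{\hspace{2.5em}}r}
\toprule
$h$ & $m$ & $c_m$ & $p$ & $a(g^p)$ & $a \bmod p$ & $a \le$ & $a$ \\
\midrule
$2$ & $10$ & $22$ & $5$  & $52$ & $2$  & $4$ & $2$ \\
    & $14$ & $11$ & $7$  & $52$ & $3$  & $3$ & $3$ \\
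    & $22$ & $5$  & $11$ & $52$ & $8$  & $2$ & none \\
    & $26$ & $4$  & $13$ & $52$ & $0$  & $2$ & $0$ \\
    & $30$ & $4$  & $3$  & $2$  & $2$  & $2$ & $2$ \\
    & $34$ & $3$  & $17$ & $52$ & $1$  & $1$ & $1$ \\
    & $38$ & $2$  & $19$ & $52$ & $14$ & $1$ & none \\
    & $42$ & $2$  & $3$  & $3$  & $0$  & $1$ & $0$ \\
    & $46$ & $2$  & $23$ & $52$ & $6$  & $1$ & none \\
    & $62$ & $1$  & $31$ & $52$ & $21$ & $1$ & none \\
    & $70$ & $1$  & $7$  & $2$  & $2$  & $1$ & none \\
    & $78$ & $1$  & $13$ & $7$  & $7$  & $1$ & none \\
    & $94$ & $1$  & $47$ & $52$ & $5$  & $1$ & none \\[3pt]
$3$ & $7$  & $51$ & $7$  & $248$ & $3$ & $4$ & $3$ \\
    & $13$ & $12$ & $13$ & $248$ & $1$ & $2$ & $1$ \\
    & $19$ & $6$  & $19$ & $248$ & $1$ & $1$ & $1$ \\
    & $31$ & $3$  & $31$ & $248$ & $0$ & $1$ & $0$ \\[3pt]
$4$ & $10$ & $22$ & $5$  & $26$ & $1$  & $1$ & $1$ \\
    & $26$ & $4$  & $13$ & $26$ & $0$  & $0$ & $0$ \\
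    & $34$ & $3$  & $17$ & $26$ & $9$  & $0$ & none \\
\bottomrule
\\
\end{tabular}
\caption{Solutions of \eqref{eq:bound} and~\eqref{eq:power-congruence}.  The coefficients~$c_m$ of~$T_{m+}$ are taken from~\cite{CN79}.}
\label{tab:congruences}
\end{table}

\end{appendix}

\end{document}
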